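\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\M}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\un}{\mathrm{unit}}

\begin{document}

\title[Magnetic billiards]{Magnetic billiards: Chaos in generic algebraic tables for every strong magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study billiards in a constant magnetic field. Bialy, Mironov and Shalom showed that, in a strong field, a complex singular point of a curve parallel to the boundary rules out polynomial integrals. We show that complex cusps of these curves produce chaos. Let the boundary be an oval of an algebraic curve, of any degree, satisfying explicit genericity conditions. Then for every strong field the billiard map has transverse homoclinic orbits arbitrarily close to both boundary components of the phase annulus. Hence it has positive topological entropy and no non-constant analytic integral. For convex tables there is chaos for every non-zero field. This applies to all non-circular ellipses, where chaos was observed numerically by Robnik and Berry.
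\end{abstract}

\maketitle

\section{\bf Introduction and main results}

Let $\Omega\subset\RR^2$ be a domain bounded by a smooth simple closed curve $\gamma$, oriented counterclockwise, with curvature $k$ and inner unit normal $n$. In a magnetic field of constant magnitude $\beta>0$ a unit speed particle travels counterclockwise on Larmor circles of radius $r=1/\beta$ and bounces elastically off $\gamma$. Following \cite{BMS}, we call the field \emph{strong} if
\begin{equation}\label{strong}
r<r_0/2,
\end{equation}
where $r_0$ is the largest radius of an embedded tubular neighborhood of $\gamma$. The centers of the Larmor circles meeting $\gamma$ then fill an annulus $\Omega_r$ between the parallel curves $\gamma_{\pm r}=\gamma\pm rn$. The magnetic billiard map $\M:\Omega_r\to\Omega_r$ sends each center to the next one. It preserves area and fixes the boundary pointwise \cite{BM,BMS}. If $\Omega$ is convex, $\M$ is defined near $\gamma_{-r}$ for every $\beta>0$.

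This model goes back to Robnik and Berry \cite{RB}. The disc is integrable, but their computer experiments indicate that the ellipse has chaotic regions for all $\beta>0$. Bialy and Mironov \cite{BM} found an algebraic obstruction to integrals polynomial in the velocity for weak fields. Bialy, Mironov and Shalom \cite[Theorem 1.1]{BMS} proved that in a strong field such an integral forces $\gamma_{\pm r}$ to be ovals of algebraic curves without singular points in $\CC^2$. This excludes non-circular ellipses for all strong fields, and any other non-circular table for all but finitely many. Recently Bhandari \cite{Bh} removed the exceptional values. These theorems leave room for transcendental integrals and give no information on chaos. Bialy asks in \cite{Open} whether a non-circular table can be totally integrable in a strong field.

We strengthen the conclusion from the absence of polynomial integrals to the following property. The billiard is \emph{chaotic near} $\gamma_{+r}$ (or $\gamma_{-r}$) if every neighborhood of this curve contains a hyperbolic periodic orbit of $\M$ together with a transverse homoclinic orbit. By the Birkhoff--Smale theorem, every such neighborhood then contains a horseshoe, and so a compact invariant set of positive topological entropy. Consequently no collar of the curve carries a non-constant real-analytic integral (see \cite[Ch.~III]{M2}), and no collar is foliated by invariant closed curves.

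A line in $\CC^2$ is \emph{isotropic} if it passes through one of the circular points $(1:\pm i:0)$. By an oval we mean a regular analytic simple closed real curve.

\begin{definition}\label{adm}
An irreducible real algebraic curve in $\CC^2$ is \emph{admissible} if
\begin{enumerate}
\item[(a)] its curvature tends to zero along every branch at infinity;
\item[(b)] every singular local branch in $\CC^2$ is an ordinary cusp with non-isotropic tangent;
\item[(c)] no smooth local branch in $\CC^2$ has an inflection with isotropic tangent.
\end{enumerate}
\end{definition}

Different branches may meet in any way. Condition (a) holds whenever the curve avoids the circular points, and it fails for the circle.

\begin{theorem}\label{main}
Let $\gamma=\partial\Omega$ be an oval of an admissible curve.
\begin{enumerate}
\item For every $\beta$ satisfying \eqref{strong}, the magnetic billiard in $\Omega$ is chaotic near $\gamma_{+r}$ and near $\gamma_{-r}$.
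\item If $\Omega$ is convex, it is chaotic near $\gamma_{-r}$ for every $\beta>0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{generic}
For each $d\ge2$, the conclusions of Theorem \ref{main} hold for all ovals of all curves of degree $d$ outside a proper algebraic subset, which does not depend on $\beta$. They also hold if $\Omega$ is the image of the unit disc under a polynomial of degree $d$ which is univalent near the closed disc and has simple critical points.
\end{corollary}

\begin{corollary}\label{ellipse}
For every $\beta>0$, the magnetic billiard in a non-circular ellipse has horseshoes, and hence positive topological entropy.
\end{corollary}

Theorem \ref{main} follows from a criterion for analytic tables, Theorem \ref{crit}, which also gives the next statement.

\begin{corollary}\label{analytic}
For every non-circular analytic $\gamma$ with $k>0$ there is $\beta_1>\max k$ such that the billiard is chaotic near $\gamma_{+r}$ whenever $\max k<\beta<\beta_1$.
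\end{corollary}

We expect every non-circular analytic table to be chaotic in every strong field. We do not prove this, even for all algebraic tables. In particular, we do not recover the theorem of \cite{Bh} for non-admissible tables.

The proof goes as follows. We continue $\M$ to complex values of the Lazutkin parameter, up to the nearest cusps of $\gamma$ or of its parallel curve. At a cusp, $\M$ is modeled by the outer billiard about $Y=X^\alpha$, and we show that the first \'Ecalle--Voronin coefficient \cite{V} of this model is non-zero. At the resonance $1/q$, the twist multiplies the effect of this coefficient by $q$. As a result the return map, viewed slightly below the cusps, converges to an automorphism of $\CC^2$. Liouville's theorem then forbids the separatrices to coincide.

Several ideas come from earlier work. Complex flow boxes and the continuation of separatrices to a limit map are due to Lazutkin \cite{L}, see also \cite{G}. The use of Liouville's theorem adapts an argument of Ushiki \cite{U}. Models $Y=X^\alpha$ at singular points were used by Glutsyuk and Shustin \cite{GS} for polynomially integrable outer billiards. Continuation up to the first singularities also appears in the recent work \cite{OAI} on the Birkhoff conjecture without a field.

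\section{Preliminary notions and results}\label{S2}

\subsection{The billiard map near the boundary}\label{near}
From now on $\gamma$ is analytic, with arc length $s$, unit tangent $e$ and tangent angle $\psi$. Fix $R\in\{r,-r\}$ and put
$$\gamma_R=\gamma+Rn,\qquad ds_R=(1-Rk)\,ds=ds-R\,d\psi .$$
We assume that
\begin{equation}\label{stand}
\begin{gathered}
1-Rk>0,\ \text{ and the circle of radius $r$ centered at $\gamma_R(s)$}\\
\text{meets $\gamma$ only at $\gamma(s)$, for every $s$.}
\end{gathered}
\end{equation}
This holds for both signs under \eqref{strong}, and for $R=-r$ if $\Omega$ is convex.

The \emph{Lazutkin parameter} $x\in\RR/\ZZ$ (compare \cite{BK}) is defined by
\begin{equation}\label{dx}
\ell^3dx^3=ds_R^2\,ds,\qquad \ell=\oint(1-Rk)^{2/3}ds .
\end{equation}
Write a center near $\gamma_R$ as $c=\gamma_R(x)+\eta\, n(x)$ and set
\begin{equation}\label{t}
t^2=-\frac{8R}{\ell^3}\Big(\eta\,\frac{ds_R}{dx}-\frac{\eta^2}{2}\,\frac{d\psi}{dx}\Big).
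\end{equation}
The area form of the plane is then a constant multiple of $\omega=t\,dt\wedge dx$.

The Larmor circle about $c$ meets $\gamma$ at arc lengths $s+\Delta$, where $(1-Rk)\Delta^2=-2R\eta$ to leading order. Thus the two intersection points have parameters $x\pm t/2+O(t^2)$. We regard $(x,t)$ as this circle together with the \emph{marked point} $Q$ of parameter $x+t/2+O(t^2)$. Equivalently,
\begin{equation}\label{Q}
c=Q+R\,\big(n(Q)\cos\vartheta+e(Q)\sin\vartheta\big).
\end{equation}
Since $\eta\sim-R\vartheta^2/(2-2Rk)$, the map $(Q,\vartheta)\mapsto(x,t)$ is an analytic change of coordinates near $\vartheta=0$.

The involution $\iota_0:t\mapsto-t$ changes the marked point, and the involution $\iota_1:\vartheta\mapsto-\vartheta$ is the reflection at $Q$. On $t>0$ the map $T=\iota_0\iota_1$ is $\M$ or $\M^{-1}$, so it suffices to study $T$. It preserves $\omega$, satisfies $T^{-1}=\iota_0T\iota_0$, and has the form
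\begin{equation}\label{laz}
T(x,t)=\big(x+t+O(t^3),\ t+O(t^4)\big).
\end{equation}
Indeed, write $T=(x+t+a_2t^2+\dots,\ t+b_2t^2+b_3t^3+\dots)$. Then $T^*\omega=\omega$ gives $b_2=0$, and $(\iota_0T)^2=\mathrm{id}$ gives $a_2=b_3=0$. We put
$$L(x,t)=(x+t,t).$$

\subsection{The model germ}\label{model}
For $\alpha>1$ let
$$\Lambda(\tau)=\alpha\log(1+\tau)-\log(1+\alpha\tau)=\tfrac12\alpha(\alpha-1)\tau^2+\dots$$
Let $\iota\ne\mathrm{id}$ be the local involution with $\Lambda\circ\iota=\Lambda$, and put
$$f_\alpha(\tau)=\iota(-\tau)=\tau+\tfrac23(\alpha+1)\tau^2+\dots$$
We use the coordinate
$$\zeta=\mathrm{const}\cdot(1-e^{-\Lambda})^{-1/2}\sim-\frac{3}{2(\alpha+1)\tau}.$$
In it $\iota(\zeta)=-\zeta$ and $f_\alpha(\zeta)=\zeta+1+O(\zeta^{-2})$. There is no term in $1/\zeta$ because $\iota f_\alpha$ is an involution. Hence the Fatou coordinates
$$Z_\pm(\zeta)=\lim_{m\to\infty}\big(f_\alpha^{\pm m}(\zeta)\mp m\big)=\zeta+O(1/\zeta)$$
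exist for large $\zeta$ with $|\arg(\pm\zeta)|<3\pi/4$. The map $h=Z_+\circ Z_-^{-1}$ commutes with $\zeta\mapsto\zeta+1$, so for $\im\zeta\ll0$
$$h(\zeta)=\zeta+\sum_{m\ge1}\Theta_m(\alpha)\,e^{-2\pi im\zeta}.$$

\begin{theorem}\label{horn}
If $1<\alpha\le3$ and $\alpha\ne2$, then $\Theta_1(\alpha)\ne0$.
\end{theorem}

\subsection{Complex points of the boundary}
A \emph{complexification} of $\gamma$ is a connected Riemann surface $\Sigma\supset\gamma$ to which complex conjugation extends, and on which the position vector $\gamma$ and the normal $n$ extend meromorphically. Scalar products are extended bilinearly. We denote by $z,w$ the coordinates in $\CC^2$ which restrict to the complex coordinate of $\RR^2$ and its conjugate. A \emph{unit} is a holomorphic germ which does not vanish at the origin.

Suppose $\gamma$ and $n$ are holomorphic at a point of $\Sigma$, and $ds$, $ds_R$ vanish there to orders $a-1$, $b-1$. We call the point \emph{regular} if $a=b=1$, and a \emph{cusp} if $a\ne b$ and $a\le2b$. We call a point \emph{isotropic} if, after a translation and possibly an exchange of $z$ and $w$, the function $z$ has a double zero there and the curve is
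$$w=W(z),\qquad W(0)=W'(0)=0\ne W''(0).$$

\begin{proposition}\label{local}
\begin{enumerate}
\item At a regular or isotropic point, $x$ is a local coordinate and $T$ is holomorphic near $(x,0)$.
\item At a cusp with local coordinate $\xi$ we have $x-x_*=\xi^{(a+2b)/3}\cdot\un$ for a constant $x_*$. Put $\kappa=t/(x-x_*)$. Then $T$ is holomorphic in $(\xi,\kappa)$ near the origin and has the form $(\xi\cdot\un,\ \kappa\cdot\un)$. On $\{\xi=0\}$ it is the germ $f_\alpha$ with $\alpha=1+a/b$ and $\zeta=1/\kappa$.
\end{enumerate}
\end{proposition}

Thus $|dx|$ is a flat metric on the set of these points, with conical singularities exactly at the cusps, and $\gamma$ is a closed geodesic.

\begin{theorem}\label{crit}
Assume \eqref{stand}. Let $\Sigma$ be a complexification of $\gamma$ consisting of regular points, isotropic points and cusps. Suppose that for some $\sigma'$ the set of points at $|dx|$-distance at most $\sigma'$ from $\gamma$ is compact and contains a cusp. Then the billiard is chaotic near $\gamma_R$.
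\end{theorem}

\subsection{Flow boxes and splitting of separatrices}
Two more results enter the proof of Theorem \ref{crit}. A holomorphic map is called real if it commutes with conjugation.

\begin{lemma}\label{box}
Let $x_0\in\RR$. Let $T$ be a real holomorphic map of the form \eqref{laz}, preserving $\omega$, defined near the segment $\{\re x=x_0,\ |\im x|\le H,\ t=0\}$. For every small $\delta>0$ and all large $q$ there is a real holomorphic map $\Phi$ on
$$V=\Big\{\Big|\re\frac{x-x_0}{t}\Big|<2,\quad\Big|\im\frac{x-x_0}{t}\Big|<qH,\quad|qt-1|<2\delta\Big\}$$
such that $\Phi^*\omega=\omega$, $\Phi\circ T=L\circ\Phi$ on $V\cap T^{-1}V$, and
$$\Phi(x,t)=\big(x+O(q^{-2}),\ t+O(q^{-3})\big).$$
\end{lemma}

In the next theorem all maps commute with $\theta\mapsto\theta+2\pi$. A map is \emph{exact} if it changes $p\,d\theta$ by the differential of a periodic function.

\begin{theorem}\label{split}
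Let $G$ be a holomorphic automorphism of $\CC^2$ such that
$$G(\theta,p)=\big(\theta+p+O(e^{-i\theta}),\ p+A(p)e^{-i\theta}+O(e^{-2i\theta})\big),\qquad A(0)\neq0,$$
as $\im\theta\to-\infty$, locally uniformly in $p$. Let $\PP_q$ be a sequence of exact real holomorphic maps and let $Y_q\to+\infty$. Suppose that for every $M$ the maps $\PP_q$ are eventually defined on $\{0\le\im\theta\le Y_q+M,\ |p|\le M\}$, and that uniformly on this set
$$\PP_q(\theta,p)-G(\theta-iY_q,p)-(iY_q,0)\longrightarrow0 .$$
Then for large $q$ the map $\PP_q$ has a hyperbolic fixed point with a transverse homoclinic orbit in the real annulus $(\RR/2\pi\ZZ)\times(-1,1)$.
\end{theorem}

We prove Theorem \ref{crit} in Section \ref{Scrit}, and the other results of this section in Sections \ref{Saux} and \ref{Ssplit}.

\section{\bf Proof of main Theorem \ref{main} and Corollaries \ref{generic}--\ref{analytic}}

\begin{proof}[Proof of Theorem \ref{main}]
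In the coordinates $z,w$ we have $n=(u,1/u)$, where $u^2=-dz/dw$ and $d\psi=du/(iu)$. Let $\overline\Sigma$ be the compact Riemann surface of the field $\CC(z,w,u)$. It is the normalization of the given curve, or a double cover of it branched only where $u=0,\infty$. Let $\Sigma$ be the part where $z$ and $w$ are finite.

On a smooth branch with non-isotropic tangent $a=1$, so the point is regular or a cusp. At an ordinary cusp with non-isotropic tangent, $ds$ has a simple zero and $d\psi\ne0$, so $(a,b)=(2,1)$. By conditions (b) and (c), all other points of $\Sigma$ are isotropic.

At a point of $\overline\Sigma\setminus\Sigma$ the form $ds$ has a pole of order at least two. If $u$ is finite and non-zero, this follows from $d\gamma=e\,ds$. Otherwise $d\psi$ has a simple pole, and it follows from $ds=d\psi/k$ and (a). Since $k\to0$, the cubic differential \eqref{dx} has a pole of order at least six there. Hence closed bounded subsets of $(\Sigma,|dx|)$ are compact.

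It remains to find a cusp. The divisor of \eqref{dx} has degree $6g-6$, where $g$ is the genus of $\overline\Sigma$. If there were no zeros, we would have $g=0$ and a single pole, of order six. Then $(\Sigma,|dx|)$ would be the Euclidean plane, which has no closed geodesic. So Theorem \ref{crit} applies whenever \eqref{stand} holds.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{generic} and \ref{ellipse}]
On a branch centered at a non-circular point at infinity, $z$ and $w$ have poles of the same order. So $d\psi$ is holomorphic, $ds$ has a pole, and $k\to0$. Therefore a projective curve is admissible unless it is singular, passes through a circular point, or has an inflectional tangent through a circular point. These conditions define an algebraic subset. It is proper, since any non-singular curve can be moved out of it by a projective transformation. A non-circular ellipse satisfies none of the three conditions.

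For the image of the disc under a polynomial $P$, the curve is $z=P(\lambda)$, $w=\overline P(1/\lambda)$. The zeros of $dz$ and $dw$ in $\CC^*$ are simple and lie on opposite sides of the unit circle. This gives (b) and (c). Finally $|k|\asymp|\lambda|^{-(d-1)/2}$ as $\lambda\to\infty$, and symmetrically as $\lambda\to0$, which gives (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{analytic}]
Let $\varrho(\psi)=1/k$ and $R=r<r_*=\min\varrho$. Then \eqref{stand} holds by Blaschke's rolling theorem. Take for $\Sigma$ an annulus $|\im\psi|<h_3$ on which $\varrho$ is holomorphic and has no zeros. Here $\ell|dx|=|\varrho-r|^{2/3}|\varrho|^{1/3}|d\psi|$, the zeros of $\varrho-r$ are cusps, and all other points are regular. As $\varrho$ is not constant, there are $0<h_1<h_2<h_3$ with $\varrho\ne r_*$ for $h_1\le|\im\psi|\le h_2$. When $r\to r_*$, the distance from $\gamma$ to $\{|\im\psi|=h_2\}$ stays bounded below, while some zero of $\varrho-r$ approaches $\gamma$. So Theorem \ref{crit} applies.
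\end{proof}

\section{Proof of Theorem \ref{crit}}\label{Scrit}

\subsection{The slit strip}
Let $\sigma>0$ be the distance from $\gamma$ to the nearest cusp. The inverse of $x$ continues along the geodesics orthogonal to $\gamma$ to a local isometry from the strip $|\im x|<\sigma$ into $\Sigma$. By compactness it extends continuously to the closed strip. A shortest path to the nearest cusp is one of these geodesics, so some boundary points are mapped to cusps.

By Proposition \ref{local} such points are isolated, the map continues analytically around them, and it extends holomorphically across all other boundary points. Denote the exceptional points by
$$x_j=u_j+i\sigma\quad\text{and}\quad\bar x_j,\qquad u_j<u_{j+1},\quad u_{j+N}=u_j+1,$$
and let $d(x)$ be the distance to this set. For small $\epsilon_0>0$ we obtain a continuation to the strip $|\im x|<\sigma+2\epsilon_0$ slit along $\{\re x=u_j,\ |\im x|\ge\sigma\}$.

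For $x$ in the slit strip and $|t|<c\,d(x)$, the map $T(x,t)=(x',t')$ is holomorphic and
\begin{equation}\label{step}
x'=x+t+O\big(|t|^3/d^2\big),\qquad t'=t+O\big(|t|^4/d^3\big).
\end{equation}
Away from the cusps this follows from \eqref{laz} and compactness. Near a cusp, both remainders are $O(d)$ on the disc $|t|<cd$ by Proposition \ref{local}, so \eqref{step} follows from \eqref{laz} and the Schwarz lemma. The corresponding estimates hold for $T^{-1}=\iota_0T\iota_0$.

\subsection{Flow boxes between the slits}
We choose $\delta$ small, then $K$ large, and then let the integer $q$ tend to infinity. For $j=1,\dots,N$ apply Lemma \ref{box} with $x_0=(u_{j-1}+u_j)/2$ and $H=\sigma+\epsilon_0$. This gives maps $\Phi_j$ on sets $V_j$. Put $\Phi_{N+1}(x,t)=\Phi_1(x-1,t)+(1,0)$. We extend $\Phi_j$ to
$$B_j=\Big\{u_{j-1}-\frac5q<\re x<u_j+\frac5q,\quad|\im x|<\sigma-\frac Kq,\quad|qt-1|<\delta\Big\}.$$

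Iterate a point $(x,t)\in B_j$ towards $V_j$ by $T$ or $T^{-1}$, and call the iterates $(x^{(m)},t^{(m)})$. As long as $|qt^{(m)}-1|<2\delta$, the steps are $\pm(1+O(\delta))/q$. So the orbit moves almost horizontally, meets no slit, and satisfies
$$d(x^{(m)})\ge c\,\big(d(x)+m/q\big).$$
By \eqref{step} the total change of $t$ is $O(q^{-3}d(x)^{-2})=O(q^{-1}K^{-2})$. Hence the condition on $t^{(m)}$ persists, and the orbit crosses $V_j$ in one run of consecutive points. The equation $\Phi_j\circ T=L\circ\Phi_j$ now defines the extension, which is real, holomorphic and preserves $\omega$.

Summing the second estimate in \eqref{step} shows that $t\circ\Phi_j$, which is constant along the orbit, differs from $t^{(m)}$ by $O(q^{-3}(d(x)+m/q)^{-2})$. Summing this together with the first estimate in \eqref{step}, we obtain
\begin{equation}\label{Phi}
\Phi_j(x,t)=\big(x+O(q^{-2}d^{-1}),\ t+O(q^{-3}d^{-2})\big).
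\end{equation}
This holds on $B_j$ and along the orbit segments just used, with constants independent of $K$ and $q$.

\subsection{Transition maps}
In the variables $(qx,qt)$ the maps $\Phi_j$ are $O(1/K)$-close to the identity. So $H_j=\Phi_{j+1}\circ\Phi_j^{-1}$ is defined, and satisfies \eqref{Phi}, for
$$|\re x-u_j|<4/q,\qquad|\im x|<\sigma-2K/q,\qquad|qt-1|<\delta/2 .$$
Put $\zeta=(x-x_j)/t$ and $\zeta^*=(x-\bar x_j)/t$. Since $H_j$ commutes with $L$, it extends to $\{\im\zeta\le-3K,\ \im\zeta^*\ge3K,\ |qt-1|<\delta/2\}$. The functions
$$F_1=\log\frac{t\circ H_j}{t},\qquad F_2=\zeta\circ H_j-\zeta$$
are $1$-periodic in $\zeta$ for fixed $t$.

We first let $q\to\infty$ with $\zeta$ and $\nu=qt$ in a compact set. By Proposition \ref{local}, $T$ tends to a map $(\zeta,\nu)\mapsto(f_{\alpha_j}(\zeta),\nu\,\varphi(\zeta))$, where $\alpha_j\in(1,3]\setminus\{2\}$. Applying \eqref{Phi} at the $m$-th backward iterate, we get for fixed $m$ and large $q$
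$$\zeta\circ\Phi_j=\zeta\circ T^{-m}+m+O(1/m),\qquad\nu\circ\Phi_j=\nu\circ T^{-m}+O(1/m^2).$$
Let $q\to\infty$ and then $m\to\infty$. We find that $\zeta\circ\Phi_j\to Z_-(\zeta)$, and that $(\nu\circ\Phi_j)/\nu$ tends to a function of $\zeta$ alone. The same holds for $\Phi_{j+1}$ with $Z_+$. Since $H_j$ preserves $\nu^2d\nu\wedge d\zeta$, it follows that
$$H_j(\zeta,\nu)\longrightarrow\big(h(\zeta),\ \nu\,h'(\zeta)^{-1/3}\big).$$
Thus the coefficient of $e^{-2\pi i\zeta}$ in $F_1$ tends to $c_j=\frac{2\pi i}{3}\Theta_1(\alpha_j)$, uniformly for $|qt-1|\le\delta/4$. By Theorem \ref{horn}, $c_j\ne0$.

By \eqref{Phi}, both $F_1$ and $F_2$ are $O(1)$ on $\im\zeta=-3K$ and $O(q)$ on $\im\zeta^*=3K$. Near the real axis $F_1=O(q^{-2})$ and $F_2=O(q^{-1})$, which bounds their mean values. Put $E=e^{-2\pi i\zeta}$ and $E^*=e^{2\pi i\zeta^*}$. Where $E$ and $E^*$ are small, the Fourier series give
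\begin{equation}\label{four}
\begin{aligned}
F_1&=(c_j+o(1))E+O\big(|E|^2+q^{-2}+q|E^*|\big),\\
F_2&=O\big(|E|+q^{-1}+q|E^*|\big).
\end{aligned}
\end{equation}

\subsection{The return map}
On the orbit space of $L$ we use the coordinates
$$\theta=2\pi x/t\pmod{2\pi},\qquad p=2\pi(q-1/t).$$
The translation $x\mapsto x-1$ becomes $S(\theta,p)=(\theta+p,p)$. Hence
$$\PP_q=S\circ H_N\circ\dots\circ H_1$$
is the return map of $T$ after one turn around the table, written in the chart $\Phi_1$.

Let $Y_q=2\pi q\sigma-\log q$. Since $2\pi\zeta=\theta+x_jp-2\pi qx_j$, we have
$$qE=e^{2\pi iqu_j}\,e^{-i(\theta-iY_q+x_jp)} .$$
On the set $\{-M\le\im\theta\le Y_q+M,\ |p|\le M\}$ we get $E=O(1/q)$ and $E^*=O(e^{-2\pi q\sigma})$. By \eqref{four}, on this set $H_j$ changes $\theta+x_jp$ by $2\pi F_2=o(1)$, and it changes $p$ by
$$\frac{2\pi}{t}\big(1-e^{-F_1}\big)=2\pi c_j\,qE+o(1).$$

The numbers $u_1,\dots,u_N$ are distinct modulo $1$. So the mean value over $q$ of $|\sum_jc_je^{2\pi iqu_j}|^2$ is $\sum_j|c_j|^2>0$. We can therefore choose a sequence $q\to\infty$ along which
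$$2\pi c_je^{2\pi iqu_j}\to A_j,\qquad A_1+\dots+A_N\ne0 .$$
After the shift of $\theta$ by $iY_q$, the map $H_j$ is then uniformly $o(1)$-close to
$$G_j(\theta,p)=\big(\theta-x_jA_je^{-i(\theta+x_jp)},\ p+A_je^{-i(\theta+x_jp)}\big).$$
This map preserves $\theta+x_jp$. It is an automorphism of $\CC^2$, whose inverse is obtained by changing the sign of $A_j$. Thus the convergence hypothesis of Theorem \ref{split} holds with $G=S\circ G_N\circ\dots\circ G_1$ and $A(0)=\sum_jA_j$.

It remains to check exactness. The form $\omega$ is proportional to $(1-p/2\pi q)^{-4}dp\wedge d\theta$. Replace $p$ by $\int_0^p(1-p/2\pi q)^{-4}dp=p+O(1/q)$, which does not affect the convergence. On the real domain, the $T$-invariant forms $\lambda_j=\Phi_j^*(p\,d\theta)$ now have the same differential as $\lambda=\mathrm{const}\cdot t^2dx$. Since $T$ fixes the circle $t=0$ pointwise, $T^*\lambda-\lambda=dF$ with $F$ periodic in $x$. The function
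$$P\longmapsto\int_P^{TP}(\lambda_j-\lambda)+F(P)$$
has zero differential, so it equals a constant $C_j$, and $C_{N+1}=C_1$ by periodicity. The period of the closed form $H_j^*(p\,d\theta)-p\,d\theta$ is $C_{j+1}-C_j$, and $S$ is exact. So $\PP_q$ is exact.

By Theorem \ref{split}, $\PP_q$ has a hyperbolic fixed point with a transverse homoclinic orbit. They correspond to a hyperbolic periodic orbit of $T$ and a transverse homoclinic orbit, both in the region $0<t<2/q$. This completes the proof of Theorem \ref{crit}.\qed

\section{Proofs of Proposition \ref{local}, Theorem \ref{horn} and Lemma \ref{box}}\label{Saux}

\begin{proof}[Proof of Proposition \ref{local}]
At a regular point the construction of Section \ref{near} applies without change.

1. \emph{Isotropic points.} Write $n=(1/y,y)$ in the coordinates $z,w$. Then $y^2=-W'(z)$, so $y$ is a local coordinate. We have $ds=y^2\cdot\un\cdot dy$ and $d\psi=\pm i\,dy/y$. Hence $dx=\un\cdot dy$ by \eqref{dx}, and $\eta=yt^2\cdot\un$ by \eqref{t}.

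The center is $\big(z+(R+\eta)/y,\ W(z)+(R+\eta)y\big)$. In terms of divided differences of $W$, the marked point $(z_1,W(z_1))$ lies on the Larmor circle when
$$(z_1-z)^2\big((R+\eta)\,W[z,z,z_1]-y\,W[z,z_1]\big)=y\,\eta\,(2R+\eta).$$
So $z_1=z+yt\cdot\un$. Write the vector from the marked point to the center as $R\,(1/A,A)$, and put $B=z_1/A$. Then $A=y\cdot\un$ and $B=y\cdot\un+t\cdot\un$, so $(y,t)\mapsto(A,B)$ is a local biholomorphism.

The reflection $\iota_1$ keeps $z_1=AB$ and replaces $A$ by $A'$, where $AA'=-W'(z_1)$. With the unit $v(z)=-W'(z)/z$ this reads
$$\iota_1(A,B)=\big(B\,v(AB),\ A/v(AB)\big).$$
So $\iota_1$ and $T$ are holomorphic.

2. \emph{Cusps.} Put the origin of $\CC^2$ at $\gamma(0)$. Near $\gamma_R(0)$ use the coordinates
$$X=\langle c,e(0)\rangle,\qquad Y=\big(\langle c,c\rangle-R^2\big)/2R .$$
Let $s\sim s_0\xi^a$ and $s_R\sim s_1\xi^b$, measured from the cusp, and let $s_2=s_0s_1/(\alpha R)$. Along $\gamma_R$ we have $dX=\langle e,e(0)\rangle ds_R$ and $dY=\langle\gamma,e\rangle ds_R/R$. So $X\sim s_1\xi^b$ and $Y\sim s_2\xi^{a+b}$ on $\gamma_R$.

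Take the point \eqref{Q} with $Q=\gamma(\xi_1)$ and $R\sin\vartheta=s_1\xi_1^b\tau$. Its coordinate $Y$ exceeds that of $\gamma_R(\xi_1)$ by $\langle\gamma,e\rangle\sin\vartheta+\langle\gamma,n\rangle(\cos\vartheta-1)$. Therefore
$$X=s_1\xi_1^b\big(1+\tau+O(\xi_1)\big),\qquad Y=s_2\xi_1^{a+b}\big(1+\alpha\tau+O(\xi_1)\big).$$
For the point $\gamma_R(\xi)+\eta\,n(\xi)$ with $\eta=s_2\xi^{a+b}\hat\eta$ we have
$$X=s_1\xi^b\big(1+O(\xi)\big),\qquad Y=s_2\xi^{a+b}\big(1+\hat\eta+O(\xi)\big).$$
The remainders are holomorphic in $(\xi_1,\tau)$ and in $(\xi,\hat\eta)$ respectively. Equating the two points and using the implicit function theorem, we get holomorphic functions
$$\xi=\xi_1\big((1+\tau)^{1/b}+O(\xi_1)\big),\qquad\hat\eta=e^{-\Lambda(\tau)}-1+O(\xi_1).$$

For $\xi_1\ne0$ the function $\hat\eta$ vanishes to second order at $\tau=0$. Hence $\hat\eta=\tau^2\cdot\un$. Formula \eqref{dx} gives the stated form of $x-x_*$, and then \eqref{t} gives $\kappa^2=\hat\eta\,(\mathrm{const}+O(\xi))$ with a non-zero constant. So $(\xi_1,\tau)\mapsto(\xi,\kappa)$ is a local biholomorphism preserving both axes. Finally $\iota_1$ is $\tau\mapsto-\tau$ and $\iota_0$ is $\kappa\mapsto-\kappa$. On $\{\xi=0\}$ we therefore get $T=f_\alpha$ and $1/\kappa=\mathrm{const}\cdot\zeta$. The constant is $1$ by \eqref{laz}.
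\end{proof}

\begin{proof}[Proof of Theorem \ref{horn}]
1. We have
$$\Lambda'(\tau)=\frac{\alpha(\alpha-1)\tau}{(1+\tau)(1+\alpha\tau)}=\frac{\alpha(\alpha-1)}{\alpha\tau+\tau^{-1}+1+\alpha}.$$
Thus $\Lambda$ is the Schwarz--Christoffel map of the upper half-plane onto the strip $-\pi<\im\lambda<(\alpha-1)\pi$ slit along $[0,\infty)$. The interval $(-\infty,-1)$ goes to the upper side, $(-1,-1/\alpha)$ to the lower side, and $(-1/\alpha,\infty)$ to the slit.

Let $I$ be the preimage of $(-\infty,0)$. It is an arc from $-1$ to $0$, which together with $[-1,0]$ bounds the domain $D=\{\im\Lambda<0\}$. Since $\re\Lambda'>0$ for $\re\tau\ge0$, $\tau\neq0$, we have $\im\Lambda>0$ when $\re\tau\ge0$ and $\im\tau>0$. So $I$ and $D$ lie in the open second quadrant.

Let $\Pi=\{0<\im\lambda<\pi\}$. Define a holomorphic map $g$ on $\Pi$ by
$$g\big(\overline{\Lambda(\tau)}\big)=\Lambda(-\bar\tau),\qquad\tau\in D .$$
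It extends continuously to the boundary of $\Pi$ and to its two ends. For $\tau\in D\cup I$,
$$0<\im\Lambda(-\bar\tau)<\alpha\arg(1-\bar\tau)<\alpha\arg(1+\tau)\le\arg(1+\alpha\tau)<\pi .$$
Hence $g$ maps $\Pi\cup(-\infty,0)$ into $\Pi$. It maps $(0,\infty)$, the line $\im\lambda=\pi$ and both ends into $(0,\infty)$. By reflection, $g$ extends to a bounded self-map of $\widetilde\Pi=\{|\im\lambda|<\pi\}\setminus(-\infty,0]$.

2. The equation $\lambda=\Lambda(\tau)$ identifies the part of $\widetilde\Pi$ near $0$ with the set of large $\zeta$ with $\re\zeta<0$. Under this identification $\Pi$ corresponds to $\im\zeta>0$, and $g$ to $f_\alpha^{-1}$. By Vitali's theorem $g^m\to0$ on all of $\widetilde\Pi$. So $Z_-=\lim(\zeta\circ g^m+m)$ extends holomorphically to $\widetilde\Pi$.

The harmonic function $\phi=\im Z_-$ is positive on $\Pi$, vanishes on $(0,\infty)$ and satisfies $\phi\circ g=\phi$. By this equation, $\phi|_\Pi$ extends continuously to $\overline\Pi\setminus\{0\}$, and it vanishes on the line $\im\lambda=\pi$ and at both ends. We set $\phi=0$ for $\im\lambda>\pi$, and obtain a subharmonic function on the upper half-plane.

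3. Let $\Delta$ be the open second quadrant with $\overline D$ removed. On $\Delta$ consider
$$U(\tau)=\phi(\Lambda(\tau))-\phi(\Lambda(-\bar\tau)).$$
The second term is harmonic, since $0<\im\Lambda(-\bar\tau)<(\alpha-1)\pi/2\le\pi$. The function $U$ vanishes on the imaginary axis, and it vanishes on $I$ because $\phi\circ g=\phi$. It tends to $0$ at $-1$ and at $\infty$.

Near $\tau=0$, regard $Z_\pm$ as functions of $\tau$. From $-\tau=\iota f_\alpha(\tau)$ and $Z_-\circ\iota=-Z_+$ we get $Z_-(-\bar\tau)=-\overline{Z_+(\tau)}-1$. Since $f_\alpha$ is real, it follows that
\begin{equation}\label{Uexp}
U=\im(Z_--Z_+)=-\im\sum_{m\ge1}\overline{\Theta}_m\,e^{2\pi imZ_-}.
\end{equation}
In particular $U\to0$ at $\tau=0$.

If $\alpha<2$, then $U$ is harmonic in $\Delta$ and positive on the remaining side $(-\infty,-1)$. So $U>0$ in $\Delta$. If $2<\alpha\le3$, then $U$ is subharmonic, vanishes on all of $\partial\Delta$, and is negative near $(-\infty,-1)$. So $U<0$ in $\Delta$.

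Near $0$ we have $\re\zeta=0$ on $I$ and $\re\zeta=-\frac12+o(1)$ on the imaginary axis. So $Z_-$ maps the tip of $\Delta$ onto a region asymptotic to the half-strip $-\frac12<\re Z<0$, $\im Z\gg0$. As $U\ne0$, some $\Theta_m$ is non-zero. If the first such $m$ were at least $2$, then \eqref{Uexp} would change sign in this region. Hence $\Theta_1\ne0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{box}]
Let $x_0=0$. Suppose $T=(x+t+at^m+\dots,\ t+bt^{m+1}+\dots)$ with $m\ge3$. The change $(x+ut^{m-1},\ t+vt^m)$, where $v'=-b$ and $u'=v-a$, removes both terms. Finitely many such changes make $T-L$ vanish to any prescribed order in $t$. In the coordinates $\xi=x/t$, $\nu=qt$ we then have $L(\xi,\nu)=(\xi+1,\nu)$ and $|T-L|\le q^{-10}$ on $D_1$, where
$$D_\lambda=\{|\re\xi|<3+\lambda,\ \ |\im\xi|<qH+\lambda,\ \ |\nu-1|<(2+\lambda)\delta\}.$$

We remove the remaining error by Newton's method. Let $T=L+F$ with $|F|\le\varepsilon$ on $D_\lambda$, and let $H'=qH+\lambda-\eta$. Put
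$$U(\xi,\nu)=\frac1{2i}\int_{-iH'}^{iH'}F(\xi_1,\nu)\cot\pi(\xi-\xi_1)\,d\xi_1,\qquad0<\re\xi<1 .$$
By the residue theorem, $U$ continues to a real solution of $U\circ L-U=-F$. Indenting the contour gives $|U|\le Cq\eta^{-1}\varepsilon$ on $D_{\lambda-2\eta}\cup L(D_{\lambda-2\eta})$. The map $\Psi=\mathrm{id}+U$ satisfies
$$\Psi\circ T-L\circ\Psi=U\circ(L+F)-U\circ L .$$
If $q\eta^{-2}\varepsilon$ is small, Cauchy's estimates give $|\Psi T\Psi^{-1}-L|\le Cq\eta^{-2}\varepsilon^2$ on $D_{\lambda-4\eta}$. We repeat this step with $\eta=2^{-4},2^{-5},\dots$. The compositions converge on $D_{1/3}\cup L(D_{1/3})$ to a conjugacy between $T$ and $L$ which is $O(q^{-9})$-close to the identity.

In the resulting coordinates $\omega=q^{-3}\mu(\xi,\nu)\,\nu^2d\nu\wedge d\xi$, where $\mu=1+O(q^{-2})$ is $1$-periodic in $\xi$. Let $\mu_0(\nu)$ be its mean value. The last change
$$\tilde\xi=\int_0^\xi\frac{\mu}{\mu_0}\,d\xi=\xi+O(q^{-1}),\qquad\tilde\nu^3=1+3\int_1^\nu\mu_0\,\nu^2d\nu=\nu^3+O(q^{-2})$$
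commutes with $L$ and restores $\omega$. The composition of all these changes is the required map $\Phi$.
\end{proof}

\section{Proof of Theorem \ref{split}}\label{Ssplit}

We drop the index $q$. All constants are independent of it.

\subsection{Reduction to a pendulum}
Write $\PP=\mathrm{id}+(u,v)$. Since $\PP$ is real, $u$ and $v$ are bounded for $|\im\theta|\le Y$, $|p|\le2$. So their Fourier coefficients $u_m(p)$, $v_m(p)$ are $O(e^{-|m|Y})$. By hypothesis $u_0(p)\to p$ and $e^Yv_{-1}(p)\to A(p)$. Exactness gives $\int_0^{2\pi}v\,(1+u_\theta)\,d\theta=0$, whence $v_0=O(e^{-2Y})$.

Take $u_0(p)$ as the new coordinate $p$. After a real shift of $\theta$, the first harmonic of the increment of $p$ at $p=0$ is $\epsilon^2\sin\theta$. Here $\epsilon>0$ and $\epsilon^2\asymp e^{-Y}$, because $A(0)\ne0$. Put
$$\rho=\epsilon\,e^{|\im\theta|/2},\qquad s=2\epsilon\sin(\theta/2).$$
For $\rho$ less than a small constant and $|p|\le10\rho$, the map takes the form
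\begin{equation}\label{pend}
\theta'=\theta+p+O(\rho^2),\qquad p'=p+\epsilon^2\sin\theta+O(\rho^3).
\end{equation}

In the variables $(\theta,p/\epsilon)$ the implicit function theorem gives a real hyperbolic fixed point with $\theta=O(\epsilon)$, $p=O(\epsilon^2)$ and multipliers $1\pm\epsilon+O(\epsilon^2)$. We translate it to the origin, which keeps \eqref{pend}. The remainders now vanish on $2\pi\ZZ\times\{0\}$, and $|s|\asymp\rho$ when $\theta$ is away from $2\pi\ZZ$. By the Schwarz lemma, for $|p|\le2|s|$ the remainders in \eqref{pend} are $O(\rho|s|)$ and $O(\rho^2|s|)$. Hence the energy $\mathcal E=p^2-s^2$ satisfies
\begin{equation}\label{energy}
|\mathcal E\circ\PP-\mathcal E|\le C_1\rho^2|s|^2\qquad\text{for }|p|\le2|s| .
\end{equation}

\subsection{The complex separatrices}
Let $\theta_0(\tau)=4\arctan e^{\epsilon\tau}$. Along this solution $\theta_0'=s=2\epsilon/\cosh\epsilon\tau$, with poles on $\mathcal Z=\frac{i\pi}{\epsilon}(\ZZ+\frac12)$. For a large constant $K$ consider the simply connected domain
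$$\mathcal U=\{\tau:\ \re\tau<\dist(i\im\tau,\mathcal Z)-K\},$$
and continue $\theta_0$ to it from the real axis. Let $D(\tau)=\dist(\tau,\mathcal Z)$. We have
\begin{equation}\label{tanh}
e^{i\theta_0/2}=-\tanh(\epsilon w/2),\qquad w=\tau-\frac{i\pi}{2\epsilon}.
\end{equation}
So, on the $2$-neighborhood of $\mathcal U$ and with constants independent of $K$,
$$\rho\asymp\epsilon+1/D,\qquad|s|\asymp\rho\,e^{\epsilon\re\tau},\qquad ds/d\tau=O(\rho|s|).$$
In particular $\rho=O(\epsilon+1/K)$ is small.

Take a point $(\theta_0(\tau),p)$ with $p=s\sqrt{1+\mathcal E/s^2}$ and $|\mathcal E|\le|s|^2/10$. Its image is $(\theta_0(\tau'),p')$, where
\begin{equation}\label{tau}
\tau'=\tau+p/s+O(\rho),\qquad p'/s(\tau')=p/s+O(\rho).
\end{equation}
Thus $|\tau'-\tau-1|<1/4$.

For $\tau\in\mathcal U$ let $b(\tau)$ be the supremum of $\sum_{m\ge1}(\rho^2|s|^2)(\tau_m)$ over all sequences with $\tau_0=\tau$ and $|\tau_m-\tau_{m-1}+1|\le1/2$. Such sequences stay in $\mathcal U$. They satisfy $\re\tau_m\le\re\tau-m/2$ and $|\arg(\tau-\tau_m)|\le\pi/6$, whereas $|\arg(\tau-\tau_*)|>\pi/4$ for all $\tau_*\in\mathcal Z$. So $D(\tau_m)\ge c\,(D(\tau)+m)$, and
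$$b(\tau)\le Ce^{2\epsilon\re\tau}\sum_{m\ge1}\big(\epsilon^4e^{-\epsilon m}+(D(\tau)+m)^{-4}\big)\le C'\rho|s|^2 .$$
We fix $K$ so large that $C_1b\le|s|^2/10$ for small $\epsilon$.

Consider the real holomorphic functions $\mathcal E(\tau)$ on $\mathcal U$ with $|\mathcal E|\le C_1b$. They form a convex set, compact for locally uniform convergence. Each of them defines a curve $p=s\sqrt{1+\mathcal E/s^2}$ over $\theta_0(\tau)$. By Rouch\'e's theorem, every $\tau'\in\mathcal U$ is the image under \eqref{tau} of exactly one $\tau$ with $|\tau-\tau'+1|<1/2$. The energy of the image point is a new holomorphic function of $\tau'$. It lies in the same set, by \eqref{energy} and the definition of $b$.

This transformation is continuous, so it has a fixed point by the Schauder--Tychonoff theorem. We get a curve
$$\big(\theta_0(\tau),p^-(\tau)\big),\qquad p^-=s\,(1+O(\rho)),\qquad\tau\in\mathcal U,$$
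which is mapped into itself by $\PP^{-1}$, with $\tau\mapsto\tau-1+O(\rho)$. Its real part is an arc $W^u$ of the unstable manifold of $(0,0)$.

The conjugate of $\PP^{-1}$ by $\theta\mapsto2\pi-\theta$ also has the form \eqref{pend}. In the same way we get a forward invariant curve $(\theta_0(\tau),p^+(\tau))$ over $-\mathcal U$, where $\theta_0$ is now continued through $-\mathcal U$. Its real part is an arc $W^s$ of the stable manifold of $(2\pi,0)$. The two continuations of $\theta_0$ agree on the square
$$\mathcal U_0=\Big\{|\re\tau|+|\im\tau|<\frac{\pi}{2\epsilon}-K\Big\}\subset\mathcal U\cap(-\mathcal U).$$

\subsection{The separatrices do not coincide}
Suppose that $p^-\equiv p^+$ on $\mathcal U_0$ for infinitely many $q$. Return to the original coordinates, subtract $iY$ from $\theta$, and use the parameter $w$ of \eqref{tanh}. By Montel's theorem, along a subsequence the two curves converge to curves
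$$\Gamma^\pm:\quad\theta=c_0-2i\log w,\qquad p=-\frac{2i}{w}+O(w^{-2}),\qquad\pm\re w>K-|\im w| .$$
They coincide near the far part of the negative imaginary axis. The automorphism $G^{\pm1}$ maps $\Gamma^\pm$ into itself by a map $f_\pm(w)=w\pm1+O(1/w)$.

On slightly smaller sectors $f_\pm'=1+O(w^{-2})$. So the product
$$\chi_\pm'=\prod_{m\ge0}f_\pm'\circ f_\pm^m=1+O(1/w)$$
converges. Its primitive $\chi_\pm$ satisfies $\chi_\pm\circ f_\pm=\chi_\pm\pm1$ and is univalent far out in the sector. Its image contains a sector $\{|\arg(\pm\chi-K')|<2\pi/3\}$.

Let $\Psi^\pm$ be the parametrization of $\Gamma^\pm$ by $\chi_\pm$. It satisfies $\Psi^\pm(\chi+1)=G(\Psi^\pm(\chi))$. Since $G$ is an automorphism of $\CC^2$, this equation extends $\Psi^\pm$ to injective holomorphic immersions $\CC\to\CC^2$.

Consider the pairs $(\chi_1,\chi_2)$ such that $\Psi^-$ near $\chi_1$ and $\Psi^+$ near $\chi_2$ parametrize the same germ of a curve. They form the graph of a biholomorphism between non-empty open subsets of $\CC$. The graph is closed in $\CC^2$ by the identity theorem. Gluing two copies of $\CC$ along it therefore gives a connected Hausdorff Riemann surface.

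This surface contains $\CC$ as an open subset and carries a non-constant holomorphic function. By the uniformization theorem it equals each of the two copies. So the gluing map is affine. It commutes with $\chi\mapsto\chi+1$, and hence it is a translation.

The two sectors now cover a neighborhood of infinity. Thus the $p$-component of $\Psi^-$ is an entire function tending to zero at infinity, and it vanishes identically. This contradicts $p\sim-2i/w$. Hence $p^-\not\equiv p^+$ for all large $q$.

\subsection{Transversality}
The arcs $W^u$ and $W^s$ are graphs over $\theta$. Form a loop on the cylinder by following $W^u$ up to $\tau=0$, then a vertical segment, and then $W^s$. By exactness, the difference between this loop and its image encloses zero signed area. If the arcs were disjoint for $|\tau|\le2$, this difference would be a simple closed curve, since $\PP$ moves the segment to the right. So the arcs meet at some point $P$.

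The same argument for the loop through $P$ shows that the signed area between the two arcs from $P$ to $\PP(P)$ is zero. Hence the analytic function $p^--p^+$ has a real zero of odd order $l$.

The last step is standard, compare \cite{CR}. By Moser's theorem \cite{M1}, near the fixed point there are analytic coordinates in which the area-preserving map $\PP$ is
$$(X,X')\mapsto\big(\lambda(I)X,\ X'/\lambda(I)\big),\qquad I=XX',\quad\lambda(0)>1.$$
We may assume that the homoclinic orbit just found contains points $(X_0,0)$ and $(0,X_0')$ with $X_0,X_0'>0$. As $l$ is odd, the unstable manifold enters the positive quadrant from $(0,X_0')$ along an arc $X'=y_1(I)$. Likewise the stable manifold enters it from $(X_0,0)$ along an arc $X=y_2(I)$. Both $y_1$ and $y_2$ are analytic in $I^{1/l}$.

The $m$-th image of the first arc meets the second where
$$\log I+m\log\lambda(I)-\log\big(y_1(I)y_2(I)\big)=0 .$$
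For large $m$ this equation has a root $I\sim X_0X_0'\lambda(0)^{-m}$. At this root the derivative of the left side with respect to $\log I$ is $1+o(1)$, so the intersection is transverse. This completes the proof of Theorem \ref{split}.\qed

\end{document}
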